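\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=2cm]{geometry}
\usepackage[sf,bf]{titlesec}
\usepackage{microtype,enumitem,xcolor}
\usepackage[colorlinks=true,linkcolor=blue!50!black,citecolor=blue!50!black]{hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\theoremstyle{definition}
\newtheorem*{question}{Question}
\newcommand{\F}{\mathbb F_\ell}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\ord}{ord}
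\title{\sffamily\bfseries\Large Effective bounds for Fermat--Catalan equations of signature $(n,n,r)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We make the finiteness theorem of Darmon and Granville effective for the equations $x^n\pm y^n=Cz^r$, for every $C\neq0$, every $r$ with an odd prime factor and every sufficiently large $n$. The solutions in coprime integers satisfy an explicit bound, and no hypothesis on class numbers is made. We also bound the rational solutions of Catalan's equation with these exponents, and the solutions of the strong Fermat equation for every prime $p\ge7$, regular or not. The proof attaches to a solution an infinite tower of curves, over a number field of bounded degree, in which the solution splits completely. The arithmetic Hodge index theorem then bounds its height.
\end{abstract}

\section{Introduction}\label{sec:intro}

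In 1995 Darmon and Granville \cite{DG} proved that, for fixed nonzero integers $A,B,C$ and fixed exponents with $1/p+1/q+1/r<1$, the equation
\begin{equation}\label{eq:gfe}
 Ax^p+By^q=Cz^r
\end{equation}
has finitely many solutions in coprime integers. Their proof lifts the solutions to a curve of genus at least two over a number field and applies Faltings's theorem. It gives neither a bound for the solutions nor a procedure for finding them.

\begin{question}
Can the coprime solutions of \eqref{eq:gfe} be bounded effectively in terms of the coefficients and the exponents?
\end{question}

The signatures $(n,n,r)$ form one of the basic families. For $r=2$ and $r=3$, the equation $x^n+y^n=z^r$ was solved by Darmon and Merel \cite{DM} and Poonen \cite{Poonen}, using Frey elliptic curves over $\Q$. For a prime $r\ge5$, Darmon \cite{Darmon} proposed a program based on abelian varieties of higher dimension. It has ruled out solutions satisfying certain congruences; see \cite{CK} for $r=5$. Cyclotomic methods give partial results under hypotheses on class numbers \cite{MihFC}. To our knowledge, there is no prime $r\ge5$ for which an unconditional effective bound was known for all large $n$.

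In this paper we answer the question for $x^n\pm y^n=Cz^r$ when $n$ is large.

\begin{theorem}\label{thm:fermat}
Let $r$ be a positive integer with an odd prime factor $\ell$, and let $C$ be a nonzero integer. There is an integer $n_0(r,C)$ such that, for every $n\ge n_0(r,C)$, all integer solutions of
\begin{equation}\label{eq:main}
 x^n\pm y^n=Cz^r,\qquad \gcd(x,y)=1,
\end{equation}
satisfy
\begin{equation}\label{eq:main-bound}
 \max(|x|,|y|)\le\exp\exp\bigl(r^{\exp(n^3)}\bigr).
\end{equation}
The bound \eqref{eq:main-bound} also holds for every $n$ with a prime factor $p\ge\max(200\ell^2,|C|)$.
\end{theorem}

Together with the case $r=2$ of \cite{DM,Poonen}, this shows that for \emph{every} $r\ge2$ and all sufficiently large $n$, the coprime solutions of $x^n+y^n=z^r$ can be listed by a finite search.

Theorem~\ref{thm:fermat} comes from a statement about a single cyclotomic factor of $x^n\pm y^n$. Write $\Phi_m(x,y)=\prod_\zeta(x-\zeta y)$, where $\zeta$ runs over the primitive $m$-th roots of unity.

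\begin{theorem}\label{thm:cyclotomic}
Let $\ell$ be an odd prime, and let $m$ be a power of a prime $q$. Suppose that one of the following conditions holds.
\begin{enumerate}[label=(\roman*)]
\item $m$ is a prime and $m\ge200\ell^2$.
\item $m=\ell\ge7$.
\item $m\ge m_0(\ell)$, for a constant $m_0(\ell)$ depending only on $\ell$.
\end{enumerate}
Then all integer solutions of
\begin{equation}\label{eq:cyclotomic}
 \Phi_m(x,y)=q^ez^\ell,\qquad \gcd(x,y)=1,\quad e\ge0,
\end{equation}
satisfy
\begin{equation}\label{eq:cyclotomic-bound}
 \max(|x|,|y|)\le\exp\exp\bigl(\ell^{\exp(\varphi(m)^3)}\bigr).
\end{equation}
\end{theorem}

Case (ii) is the equation $(x^p+y^p)/(x+y)=p^ez^p$, the subject of the strong Fermat conjecture \cite{GQ}. It includes all irregular primes.

Catalan's equation was solved in integers by Mih\u{a}ilescu \cite{MihCat}. Its rational solutions are the rational points of a curve, and we bound their height.

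\begin{theorem}\label{thm:catalan}
Let $r$ be a positive integer with an odd prime factor. For every sufficiently large $n$, all rational solutions of $Y^r=X^n\pm1$ satisfy
\begin{equation}\label{eq:catalan}
 h(X)\le\exp\bigl(r^{\exp(n^3)}\bigr),
\end{equation}
where $h$ is the logarithmic Weil height.
\end{theorem}

These bounds are far too large for computation, and we do not prove that nontrivial solutions are absent. We do not compute $m_0(\ell)$. The question remains open for general coefficients and signatures.

\subsection{Method of proof}\label{sec:method}

Let $(x,y)$ solve \eqref{eq:cyclotomic}, and put $u=x/y$ and $N=\varphi(m)$. We consider the Galois $\ell$-covers of $\PP^1$ that are branched only at the primitive $m$-th roots of unity, with ramification indices dividing $\ell$. They are classified by a pro-$\ell$ group $\Gamma$ with $N-1$ generators. The absolute Galois group of $L=\Q(\mu_m,\mu_\ell)$ acts on the torsor of paths from $0$ to $u$. Because $(x,y)$ is a solution, this action is unramified outside $q\ell$, so its image $\cG$ is finitely generated.

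The first step is to show that $\cG$ grows more slowly than $\Gamma$. Our bound for the number of generators of $\cG$ is much larger than $N$. However, only $s_1$ of them act in depth one, where $s_1$ is at most the rank, modulo $\ell$-th powers, of the group generated by the cyclotomic numbers and the conjugates of $y-\zeta x$. For $m=p$ prime we prove
\begin{equation}\label{eq:intro-rank}
 s_1\le N-\lfloor\sqrt p\rfloor+2.
\end{equation}
The even part of this group has rank at most $N/2$, by the integrality of Rubin--Stark elements. The saving comes from Stickelberger relations in the odd part. For large $p$ it outweighs all the generators of greater depth. The Golod--Shafarevich inequality then gives a quotient of $\Gamma$ of exponential growth on which an open subgroup of $\cG$, of bounded index, acts trivially. We thus obtain arbitrarily large covers $Y\to\PP^1$, over a field $K$ of bounded degree, in which both $0$ and $u$ split completely.

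The second step is a form of Runge's method. Fix a point $P\in Y(K)$ above $u$, and put $h=h(u)$. At each place of $K$ dividing $x$ and not $\ell$, the point $P$ meets exactly one of the points $b$ above $0$. Let $\Lambda_b$ be the resulting intersection numbers. When the cover has degree at least $h$, the Hodge index theorem gives
\begin{equation}\label{eq:intro-hodge}
 \sum_b\Lambda_b^2\ll h\log\log h.
\end{equation}
On the other hand, $x$ cannot be a product of small primes to small powers. This forces $\sum_b\Lambda_b^2\gg h\log h$, and so $h$ is bounded.

\subsection{Related work}\label{sec:related}

Towers of curves in which a rational point splits were studied by Frey, Kani and V\"olklein \cite{FKV}. Keller and Pagano \cite{KP} and Chenal \cite{Chenal} constructed such towers over $\Q$ by the Golod--Shafarevich inequality. They use curves for which the relevant Galois group has few generators compared with the genus. Proposition~\ref{prop:tower} refines their technique, in the formulation by Galois coinvariants given in \cite{Chenal}. The refinement is needed because our Galois group may have more generators than $\Gamma$. Weighting generators and passing to an open subgroup are standard in the theory of generalized Golod--Shafarevich groups \cite{Ershov,EJ}.

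Levin \cite{Levin} applied Runge's method on unramified covers to bound integral points, where the number of relevant primes is fixed. Here it is unbounded. The use of the Hodge index theorem to compare two rational points goes back to Mumford \cite{Mumford}, and Green functions supported on discs were used with it by Bost \cite{Bost}.

The treatment of the odd and even parts by Stickelberger's theorem and by cyclotomic units follows the pattern of Mih\u{a}ilescu's proof \cite{MihCat}, which uses Thaine's theorem \cite{Thaine} when $\ell\nmid p-1$. The saving $\sqrt p$ is the one familiar from Eichler's criterion \cite{Eichler}.

Alp\"oge \cite{Alpoge} proved an effective Mordell theorem for curves mapping to Hilbert modular stacks over totally real fields of odd degree. Alp\"oge and Lawrence \cite{AL} gave an algorithm for all curves, whose termination depends on standard conjectures.

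\subsection{Layout of the paper}\label{sec:layout}

Section~\ref{sec:prelim} collects what we need about pro-$\ell$ groups, adelic divisors and covers of discs. Section~\ref{sec:tower} builds the tower attached to a solution, assuming a numerical condition. Section~\ref{sec:height} proves the height inequality. Section~\ref{sec:generators} estimates the quantities in the numerical condition. The three theorems are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\ell$ is an odd prime, and $\dim$ means dimension over $\F$. For a finite abelian group $M$ we put $\rk_\ell M=\dim M/\ell M$. Subgroups of profinite groups are closed, and generation is topological.

\subsection{Pro-\texorpdfstring{$\ell$}{l} groups}\label{sec:groups}

Let $G$ be a finitely generated pro-$\ell$ group, and let $I$ be the augmentation ideal of $\F[[G]]$. The Zassenhaus filtration is
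\begin{equation}\label{eq:zassenhaus}
 D_j(G)=\{g\in G:g-1\in I^j\}.
\end{equation}
It satisfies $[D_i,D_j]\subseteq D_{i+j}$ and $D_j^\ell\subseteq D_{\ell j}$, and a surjection $G\to G'$ maps $D_j(G)$ onto $D_j(G')$. The Frattini subgroup is $\Fr(G)=D_2(G)$. Its iterates satisfy
\begin{equation}\label{eq:frattini}
 \Fr^c(G)\subseteq D_{2^c}(G).
\end{equation}

We will use the following proposition in Section~\ref{sec:construct} to bound the degrees of our covers from below.

\begin{proposition}\label{prop:GS}
Let $Q$ be the quotient of a free pro-$\ell$ group $F$ of rank $d$ by a set of relators consisting, for each $i\ge1$, of at most $r_i<\infty$ elements of $D_i(F)$. Suppose that $0<t<1$ and
\begin{equation}\label{eq:GS-hyp}
 1-dt+\sum_{i\ge1}r_it^i\le0.
\end{equation}
Then $|Q/D_{M+1}(Q)|\ge t^{-M}$ for every $M\ge0$.
\end{proposition}

\begin{proof}
Put $b_j=\dim\F[[Q]]/I^{j+1}$ for $j\ge0$, and $b_j=0$ for $j<0$. The Golod--Shafarevich inequality in Vinberg's form \cite{Vinberg}, \cite[Sections 2--3]{Ershov} states that
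\begin{equation}\label{eq:vinberg}
 b_j\ge1+db_{j-1}-\sum_{i\ge1}r_ib_{j-i}\qquad(j\ge0).
\end{equation}
A relator may be counted below its exact depth here, because $(b_j)$ is nondecreasing.

Suppose that $b_{k-1}\le tb_k$ for all $k<j$. Then $b_{j-i}\le t^{i-1}b_{j-1}$, so \eqref{eq:vinberg} and \eqref{eq:GS-hyp} give
\[
 b_j\ge b_{j-1}\Bigl(d-\sum_ir_it^{i-1}\Bigr)\ge b_{j-1}/t.
\]
By induction $b_M\ge t^{-M}$. Finally, $\F[[Q]]/I^{M+1}$ is a quotient of the group algebra of $Q/D_{M+1}(Q)$.
\end{proof}

\subsection{Adelic divisors}\label{sec:adelic}

Let $K$ be a number field. For a place $v$, let $|\cdot|_v$ extend the usual absolute value on $\Q_v$, let $\C_v$ be a completed algebraic closure of $K_v$, and put $n_v=[K_v:\Q_v]/[K:\Q]$. Let $Y/K$ be a smooth projective geometrically connected curve. We write $Y_v$ for its analytification over $\C_v$, in the sense of Berkovich when $v$ is finite.

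We use Zhang's integrable adelic divisors $\overline E=(E,(g_{E,v})_v)$ \cite{Zhang}, and we divide their intersection numbers by $[K:\Q]$. We need two facts about them.

The first is the Hodge index theorem of Faltings and Hriljac, in the adelic form of \cite[Theorem 1.3]{YZ}:
\begin{equation}\label{eq:hodge}
 \deg E=0\quad\Longrightarrow\quad\overline E^{\,2}\le0.
\end{equation}
By continuity it extends to real linear combinations of adelic divisors.

The second is the formula of \cite{CLT}. If the divisor underlying $\overline P$ is a point $P\in Y(K)$, then
\begin{equation}\label{eq:intersection}
 \overline E\cdot\overline P
 =h_{\overline E}(P)+\sum_vn_v\int_{Y_v}g_{P,v}\,c_1(\overline E)_v.
\end{equation}
If $P$ is not in the support of $E$, then $h_{\overline E}(P)=\sum_vn_vg_{E,v}(P)$. If $z\in K(Y)$ has a simple zero at $P$, then $h_{\overline P}(P)=\sum_vn_v(g_{P,v}+\log|z|_v)(P)$.

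\paragraph{Divisors supported on discs.}
Let $P$ and $z$ be as above. Choose radii $r_v\in|\C_v^\times|_v$, almost all equal to $1$. Let $B_v$ be the connected component of $\{|z|_v<r_v\}\subset Y_v$ containing $P$. Suppose that $z$ maps $B_v$ isomorphically onto the open disc of radius $r_v$. At archimedean places, suppose the same for a slightly larger radius. Put
\begin{equation}\label{eq:disc-green}
 g_{P,v}=\log(r_v/|z|_v)\ \text{ on }B_v,\qquad g_{P,v}=0\ \text{ outside }B_v.
\end{equation}

For almost all $v$, the set $B_v$ is the residue disc of $P$ on a smooth model, and $g_{P,v}$ is the Green function of that model. At every finite place, $g_{P,v}$ is piecewise linear, and its curvature is the Dirac mass at the boundary point of $B_v$. At an archimedean place its curvature is the uniform probability measure on $\partial B_v$. Thus \eqref{eq:disc-green} defines a semipositive, hence integrable, adelic divisor $\overline P$. Since $g_{P,v}$ vanishes on $\partial B_v$, formula \eqref{eq:intersection} gives
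\begin{equation}\label{eq:self}
 \overline P^{\,2}=\sum_vn_v\log r_v.
\end{equation}

\subsection{Covers of discs}\label{sec:discs}

The next proposition will provide the discs $B_v$ at the finite places.

\begin{proposition}\label{prop:split}
Let $v$ be a finite place, and let $G$ be a finite $\ell$-group with $\Fr^c(G)=1$. Put $\kappa=\ell^{-2c}$ if $v\mid\ell$, and $\kappa=1$ otherwise. Every finite \'etale $G$-torsor over the open disc $|z|_v<R$ over $\C_v$ is trivial over the open disc $|z|_v<\kappa R$.
\end{proposition}

\begin{proof}
Consider a closed disc of radius $R'<R$, with $R'\in|\C_v^\times|_v$. Its ring of functions is a principal ideal domain. A $\Z/\ell$-torsor over it is therefore given by $w^\ell=f$, where $f$ is a unit, and we may take $f(0)=1$. Then $|f-1|_v<1$ on the disc, and $|f-1|_v<\ell^{-2}$ on the concentric closed disc of radius $\ell^{-2}R'$.

The binomial series for $f^{1/\ell}$ converges when $|f-1|_v<1$ if $v\nmid\ell$, and when $|f-1|_v<\ell^{-\ell/(\ell-1)}$ if $v\mid\ell$. So the torsor is trivial on the whole disc in the first case, and on the smaller disc in the second.

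The same then holds for torsors under the elementary abelian group $G/\Fr(G)$. Hence, on that disc, the given $G$-torsor is induced from a $\Fr(G)$-torsor. After $c$ steps it is trivial over $|z|_v\le\kappa R'$. A section through a given point above $z=0$ is unique, so these sections glue as $R'$ tends to $R$.
\end{proof}

\section{The tower attached to a solution}\label{sec:tower}

From now on, $m$ is a power of a prime $q$, and $N=\varphi(m)\ge6$. We fix a solution of \eqref{eq:cyclotomic} with $xy\neq0$. Since $\Phi_m$ is symmetric, we may assume that $|x|\ge|y|$. Put
\begin{equation}\label{eq:notation}
 u=x/y,\qquad h=h(u)=\log|x|,\qquad L_0=\Q(\mu_m),\qquad L=L_0(\mu_\ell).
\end{equation}
Let $a_1,\dots,a_N$ be the primitive $m$-th roots of unity. Let $S$ be the set of places of $L$ dividing $q\ell\infty$, and let $G_{L,S}$ be the Galois group of the maximal extension of $L$ unramified outside $S$.

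The ideals $(x-a_iy)$ are pairwise coprime away from $q$, and their product is $(q^ez^\ell)$. Therefore, in $L_0$ and in $L$,
\begin{equation}\label{eq:valuations}
 \ord_v(x-a_iy)\equiv\ord_v(y-a_ix)\equiv0\pmod\ell\qquad(v\nmid q).
\end{equation}
Define
\begin{equation}\label{eq:W}
 W=\bigl\langle\,1-\omega\ \ (\omega^m=1,\ \omega\ne1),\quad y-a_ix\ \ (1\le i\le N)\,\bigr\rangle
 \subseteq L_0^\times/L_0^{\times\ell}.
\end{equation}
We call the solution \emph{admissible} if there are integers $0\le s_1\le s$ such that
\begin{equation}\label{eq:admissible}
 \dim W\le s_1,\qquad \dim H^1(G_{L,S},\F)\le s,\qquad
 s_1+\frac{s-s_1}{N-2}\le N-2.
\end{equation}

\subsection{The Galois action on paths}\label{sec:paths}

Put $U=\PP^1_L\setminus\{a_1,\dots,a_N\}$, with coordinate $T$. The maximal pro-$\ell$ quotient of $\pi_1(U_{\overline L},0)$ is generated by inertia elements $\gamma_1,\dots,\gamma_N$, with the single relation $\gamma_1\cdots\gamma_N=1$. Let $\Gamma$ be its quotient by the normal closure of $\gamma_1^\ell,\dots,\gamma_N^\ell$.

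The point $0$ defines an action $\alpha:G_L\to\Aut(\Gamma)$ of the absolute Galois group, and identifies a quotient of $\pi_1(U,0)$ with $\Gamma\rtimes G_L$. After the choice of a path, the point $u$ gives a section $\sigma\mapsto(\xi(\sigma),\sigma)$ of this quotient. We obtain a continuous homomorphism
\begin{equation}\label{eq:rho}
 \rho:G_L\longrightarrow\Gamma\rtimes\Aut(\Gamma),\qquad
 \rho(\sigma)=(\xi(\sigma),\alpha(\sigma)).
\end{equation}

Let $(g,\beta)\in\Gamma\rtimes\Aut(\Gamma)$ act on $\F[[\Gamma]]$ by $f\mapsto g\,\beta(f)$. This action is faithful. Let $\mathcal E_j$ be the space of linear endomorphisms of $\F[[\Gamma]]$ that map $I^k$ into $I^{k+j}$ for every $k\ge0$. For $j\ge1$, let $\cA_j$ be the subgroup of elements that act through $1+\mathcal E_j$. Then
\begin{equation}\label{eq:Aj}
 \cA_j=\{(g,\beta):g\in D_j(\Gamma),\ \ \beta(\gamma_i)\gamma_i^{-1}\in D_{j+1}(\Gamma)\text{ for all }i\}.
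\end{equation}
Indeed, suppose that $(g,\beta)$ acts through $1+\mathcal E_j$. Evaluation at $1$ gives $g\in D_j(\Gamma)$. Hence $\beta\in1+\mathcal E_j$, and evaluation at $\gamma_i-1$ gives the second condition. Conversely, the second condition implies $\beta\in1+\mathcal E_j$, because $\beta$ is multiplicative and the $\gamma_i-1$ generate $I$.

Since $\mathcal E_i\mathcal E_j\subseteq\mathcal E_{i+j}$, the group $\cA_1$ is pro-$\ell$, and $\cA_1/\cA_2$ is elementary abelian.

\begin{proposition}\label{prop:action}
The homomorphism $\rho$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item Its image is contained in $\cA_1$.
\item If $\sigma\in G_L$ fixes the $\ell$-th roots of all elements of $W$, then $\rho(\sigma)\in\cA_2$.
\item It is unramified outside $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
The quotient $\Gamma/D_2(\Gamma)$ corresponds to the cover $A\to\PP^1$ obtained by adjoining the $\ell$-th roots of the functions
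\begin{equation}\label{eq:fik}
 f_{ik}=\frac{1-T/a_i}{1-T/a_k}.
\end{equation}
This cover and its automorphisms are defined over $L$. Its fibre above $0$ consists of $L$-points, since $f_{ik}(0)=1$. So $G_L$ acts trivially on $\Gamma/D_2(\Gamma)$, which proves (i).

Let $\sigma$ be as in (ii). The values $f_{ik}(u)=(y-a_i^{-1}x)/(y-a_k^{-1}x)$ have classes in $W$. Hence $\sigma$ fixes the fibre of $A$ above $u$, and $\xi(\sigma)\in D_2(\Gamma)$. The points of $A$ above $a_j$ are defined over the field generated over $L$ by the $\ell$-th roots of the $f_{ik}(a_j)$ with $i,k\neq j$. These values also have classes in $W$, so $\sigma$ fixes those points too.

The group $\Gamma\rtimes G_L$ acts on the inverse limit of the covers of $\PP^1_{\overline L}$ defined by the finite quotients of $\Gamma$. Choose a point $\tilde a_j$ of this limit, above $a_j$, whose stabilizer in $\Gamma$ is $\langle\gamma_j\rangle$. Since $\sigma$ fixes its image in $A$, we have $\sigma\tilde a_j=g\tilde a_j$ for some $g\in D_2(\Gamma)$. Comparing stabilizers gives $\alpha(\sigma)(\gamma_j)=g\gamma_j^kg^{-1}$ for some integer $k$, and $k\equiv1\pmod\ell$ by (i). Therefore
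\[
 \alpha(\sigma)(\gamma_j)\gamma_j^{-1}=g\gamma_jg^{-1}\gamma_j^{-1}\in D_3(\Gamma).
\]
By \eqref{eq:Aj}, this proves (ii).

For (iii), let $v\notin S$, and let $O$ be a strict henselization of the local ring at $v$. The sections $0,a_1,\dots,a_N$ of $\PP^1_O$ are disjoint. Put $\mathcal U=\PP^1_O\setminus\{a_1,\dots,a_N\}$. By Grothendieck's specialization theorem \cite[XIII, 2.9]{SGA}, the maximal pro-$\ell$ quotients of $\pi_1(U_{\overline L})$ and $\pi_1(\mathcal U)$ coincide. So each finite quotient of $\Gamma$ defines a finite \'etale torsor over $\mathcal U$, and this torsor is trivial along the section $0$. It follows that the inertia group at $v$ acts trivially on $\Gamma$. Moreover, the restriction of $\xi$ to that inertia group is the monodromy of these torsors at $u$.

If $u\in\mathcal U(O)$, this monodromy is trivial. Otherwise $u$ reduces to some $a_i$. Then $y$ is a unit at $v$, and $\ell\mid\ord_v(u-a_i)$ by \eqref{eq:valuations}. By Abhyankar's lemma, over the strict localization of $\PP^1_O$ at the reduction of $a_i$, the torsor is a disjoint union of covers $w^{k}=T-a_i$ with $k\mid\ell$. Since $u-a_i$ is an $\ell$-th power in $O$, the monodromy is again trivial.
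\end{proof}

\subsection{Construction of the covers}\label{sec:construct}

Put
\begin{equation}\label{eq:tJ}
 t=\frac1{N-3/2},\qquad J=\bigl\lceil2N\log(30N^2)\bigr\rceil.
\end{equation}

\begin{proposition}\label{prop:tower}
Suppose that the solution is admissible. There is an extension $K/L$ with $[K:L]\le\ell^{N^J}$ such that, for every $M\ge1$, there is a geometrically connected Galois cover $Y\to\PP^1_K$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item The cover is \'etale over $U_K$, and its fibres above $0$ and $u$ consist of $K$-points.
\item Its group $G$ is an $\ell$-group with $D_{M+1}(G)=1$ and $|G|\ge t^{-M}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\cG=\rho(G_L)$. By Proposition~\ref{prop:action}, it is a pro-$\ell$ group with at most $s$ generators, and $\cG/(\cG\cap\cA_2)$ is elementary abelian of rank at most $s_1$. Choose a basis of $\cG/\Fr(\cG)$ adapted to the image of $\cG\cap\cA_2$, lift it, and add copies of the identity if necessary. This gives generators $\sigma_1,\dots,\sigma_s$ of $\cG$ with $\sigma_i\in\cA_2$ for $i>s_1$.

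Let $\cF$ be the free pro-$\ell$ group of rank $s$, embedded in $\F\langle\!\langle Z_1,\dots,Z_s\rangle\!\rangle$ by sending its generators to $1+Z_i$. Give $Z_i$ degree one for $i\le s_1$ and degree two for $i>s_1$. Let $\cF_j$ consist of the elements of $\cF$ congruent to $1$ modulo terms of degree at least $j$. The substitution $Z_i\mapsto\sigma_i-1$ sends terms of degree $j$ into $\mathcal E_j$. Thus the surjection $\cF\to\cG$ maps $\cF_j$ into $\cA_j$.

The quotient $\cF_j/\cF_{j+1}$ embeds in the span of the monomials of degree $j$. Their number $e_j$ satisfies $e_0=1$, $e_1=s_1$ and $e_j=s_1e_{j-1}+(s-s_1)e_{j-2}$. By induction, \eqref{eq:admissible} gives
\begin{equation}\label{eq:ej}
 \dim\cF_j/\cF_{j+1}\le e_j\le(N-2)^j.
\end{equation}
Let $\mathcal H\subseteq\cG$ be the image of $\cF_J$, and let $K$ be the fixed field of $\rho^{-1}(\mathcal H)$. By \eqref{eq:ej}, we have $[K:L]\le\ell^{N^J}$. Also, $\mathcal H$ has a generating set $\mathcal X$ consisting, for each $j\ge J$, of at most $(N-2)^j$ elements of $\cA_j$.

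Let $\pi:\Gamma\to Q$ be the quotient by the normal closure of the elements
\begin{equation}\label{eq:relators}
 g,\qquad\beta(\gamma_i)\gamma_i^{-1}\quad(1\le i\le N-1),\qquad\text{for }(g,\beta)\in\mathcal X.
\end{equation}
The pairs $(g,\beta)$ with $\pi(g)=1$ and $\pi\circ\beta=\pi$ form a closed subgroup of $\Gamma\rtimes\Aut(\Gamma)$. It contains $\mathcal X$, and hence $\mathcal H$. Consequently
\begin{equation}\label{eq:to-Q}
 \Gamma\rtimes G_K\longrightarrow Q,\qquad(g,\sigma)\longmapsto\pi(g),
\end{equation}
is a homomorphism. It is surjective on $\Gamma$ and trivial on the sections given by $0$ and $u$. The finite quotient $G=Q/D_{M+1}(Q)$ therefore defines a geometrically connected Galois cover satisfying (i).

It remains to bound $|G|$. The group $Q$ is generated by $\gamma_1,\dots,\gamma_{N-1}$. Its relators are the $N$ elements $\gamma_i^\ell$, of depth at least $3$, and lifts of the elements \eqref{eq:relators}. By \eqref{eq:Aj}, an element of $\mathcal X\cap\cA_j$ contributes one relator of depth at least $j$ and $N-1$ relators of depth at least $j+1$. The left side of \eqref{eq:GS-hyp} is thus at most
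\begin{equation}\label{eq:GS-sum}
 1-(N-1)t+Nt^3+\bigl(1+(N-1)t\bigr)\sum_{j\ge J}\bigl((N-2)t\bigr)^j.
\end{equation}
We have $1-(N-1)t=-t/2$ and $(N-2)t=1-t/2$. Since $N\ge6$, we also have $Nt^2\le3/10$ and $1+(N-1)t\le3$. So \eqref{eq:GS-sum} is at most
\[
 -\frac t5+\frac6t\,e^{-Jt/2}\le-\frac t5+\frac6t\cdot\frac1{30N^2}\le0,
\]
where we used $t>1/N$. Proposition~\ref{prop:GS} gives $|G|\ge t^{-M}$.
\end{proof}

\section{The height of a split point}\label{sec:height}

We keep the notation \eqref{eq:notation}. In this section, $K$ is a finite extension of $L$, and $f:Y\to\PP^1_K$ is a geometrically connected Galois cover, \'etale over $U_K$. We assume that its group $G$ is an $\ell$-group with $\Fr^c(G)=1$, and that its fibres above $0$ and $u$ consist of $K$-points. Put
\begin{equation}\label{eq:psi}
 \psi=2c\log\ell+\log4.
\end{equation}

\begin{proposition}\label{prop:height}
Suppose that $h\ge\max(100,\ell^2,2\psi)$ and $|G|\ge h$. Then
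\begin{equation}\label{eq:height}
 \log h\le24N[K:\Q]\,\psi.
\end{equation}
\end{proposition}

\begin{proof}
We first choose discs. For a place $v$ of $K$, put
\begin{equation}\label{eq:radii}
 \kappa_v=\begin{cases}1/4,&v\mid\infty,\\ \ell^{-2c},&v\mid\ell,\\ 1,&\text{otherwise,}\end{cases}
 \qquad
 r_v=\kappa_v\min\bigl(1,|u-a_1|_v,\dots,|u-a_N|_v\bigr).
\end{equation}
The discs $|T|_v<1$ and $|T-u|_v<r_v/\kappa_v$ contain no branch point. By Proposition~\ref{prop:split} at finite places, and by simple connectedness at archimedean places, $f$ is trivial over the discs
\begin{equation}\label{eq:two-discs}
 \Delta_v=\{|T|_v<\kappa_v\},\qquad\Delta'_v=\{|T-u|_v<r_v\}.
\end{equation}
At archimedean places it is also trivial over larger concentric discs.

Fix a point $P\in f^{-1}(u)$. Apply the construction \eqref{eq:disc-green} to $P$, with parameter $T-u$ and radii $r_v$. Apply it also to each $b\in f^{-1}(0)$, with parameter $T$ and radii $\kappa_v$. We obtain adelic divisors $\overline P$ and $\overline b$.

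We now compute their intersections. The discs about distinct points of $f^{-1}(0)$ are disjoint, and none of them contains a boundary point of another. Since $\sum_vn_v\log\kappa_v=-\psi$, formulas \eqref{eq:intersection} and \eqref{eq:self} give
\begin{equation}\label{eq:bb}
 \overline b^{\,2}=-\psi,\qquad\overline b\cdot\overline{b'}=0\quad(b\ne b').
\end{equation}
For $\overline P$ they give
\begin{equation}\label{eq:PP}
 -\overline P^{\,2}\le\psi+\sum_{i=1}^Nh(u-a_i)\le\psi+N(h+\log2)\le2Nh.
\end{equation}

Let $V$ be the set of places with $|u|_v<\kappa_v$. These places are finite, because $|x|\ge|y|$. If $v\in V$, then $|u-a_i|_v=1$ for every $i$, so $\Delta'_v=\Delta_v$. In this case $P$ lies in the disc about exactly one point $b(v)\in f^{-1}(0)$. If $v\notin V$, the two discs in \eqref{eq:two-discs} are disjoint, and neither contains a boundary point of the other. In both cases the integrals in \eqref{eq:intersection} vanish. Hence
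\begin{equation}\label{eq:Pb}
 \Lambda_b:=\overline P\cdot\overline b=\sum_{v\in V,\ b(v)=b}\lambda_v,\qquad
 \lambda_v=n_v\log\frac{\kappa_v}{|u|_v}>0.
\end{equation}
For a rational prime $\varpi$, let $\lambda_\varpi$ be the sum of the $\lambda_v$ over the places $v\in V$ above $\varpi$. Then $\lambda_\varpi=\ord_\varpi(x)\log\varpi$ for $\varpi\ne\ell$, and $\lambda_\ell=\max(0,(\ord_\ell(x)-2c)\log\ell)$. Therefore $\Lambda=\sum_b\Lambda_b=\sum_\varpi\lambda_\varpi$ satisfies
\begin{equation}\label{eq:Lambda}
 h/2\le h-\psi\le\Lambda\le h.
\end{equation}

Next we bound $\sum_b\Lambda_b^2$ from above. Put $\mu=(\Lambda+\psi)/|G|$ and
\begin{equation}\label{eq:test}
 \overline E=\psi\,\overline P+\sum_{b\in f^{-1}(0)}(\Lambda_b-\mu)\,\overline b.
\end{equation}
This divisor has degree zero. By \eqref{eq:bb} and \eqref{eq:Pb},
\[
 \overline E^{\,2}
 =\psi^2\overline P^{\,2}+2\psi\sum_b(\Lambda_b-\mu)\Lambda_b-\psi\sum_b(\Lambda_b-\mu)^2
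 =\psi^2\overline P^{\,2}+\psi\sum_b(\Lambda_b^2-\mu^2).
\]
The Hodge index theorem \eqref{eq:hodge}, together with \eqref{eq:PP}, \eqref{eq:Lambda} and $|G|\ge h$, now gives
\begin{equation}\label{eq:upper}
 \sum_b\Lambda_b^2\le2Nh\psi+\frac{(\Lambda+\psi)^2}{|G|}
 \le2Nh\psi+\frac94h\le3Nh\psi.
\end{equation}

Finally we bound the same sum from below. The $\lambda_v$ are positive, and there are at most $[K:\Q]$ places above each prime. By Cauchy--Schwarz,
\begin{equation}\label{eq:lower-1}
 \sum_b\Lambda_b^2\ge\sum_{v\in V}\lambda_v^2\ge\frac1{[K:\Q]}\sum_\varpi\lambda_\varpi^2.
\end{equation}
Suppose that the primes $\varpi\le\sqrt h$ contribute at least $\Lambda/2$ to $\Lambda$. Then Cauchy--Schwarz gives
\[
 \sum_\varpi\lambda_\varpi^2\ge\frac{\Lambda^2}{4\sqrt h}\ge\frac{h^{3/2}}{16}\ge\frac{h\log h}8,
\]
because $h\ge100$. Otherwise the primes $\varpi>\sqrt h$ contribute at least $\Lambda/2$. They are different from $\ell$, so each nonzero $\lambda_\varpi$ among them is at least $\frac12\log h$. Hence $\sum_\varpi\lambda_\varpi^2\ge\frac14\Lambda\log h\ge\frac18h\log h$. In both cases,
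\begin{equation}\label{eq:lower}
 \sum_b\Lambda_b^2\ge\frac{h\log h}{8[K:\Q]}.
\end{equation}
Comparing \eqref{eq:upper} and \eqref{eq:lower} proves \eqref{eq:height}.
\end{proof}

We combine this with the covers of Section~\ref{sec:tower}.

\begin{proposition}\label{prop:criterion}
Every admissible solution satisfies \eqref{eq:cyclotomic-bound}.
\end{proposition}

\begin{proof}
Suppose not, and put $X=\log h$, so that $X>\ell^{\exp(N^3)}$. Apply Proposition~\ref{prop:tower} with $M=\lceil X\rceil$. Since $1/t>e$, the resulting group has order $|G|\ge h$. By \eqref{eq:frattini}, we have $\Fr^c(G)=1$ for $c=\lceil\log_2(M+1)\rceil$. As $X\ge100$, we get $c\le\sqrt X$ and $\psi\le3\sqrt X\log\ell$.

The hypotheses of Proposition~\ref{prop:height} hold, and it gives $\sqrt X\le72N[K:\Q]\log\ell$. Since $[K:\Q]\le N\ell^{1+N^J}$, we obtain
\begin{equation}\label{eq:final}
 X\le\bigl(72N^2\ell^{2+N^J}\bigr)^2\le\ell^{4N^J}.
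\end{equation}
For $N\ge6$, the definition \eqref{eq:tJ} gives $J\log N+\log4\le N^3$. Hence $X\le\ell^{\exp(N^3)}$, a contradiction.
\end{proof}

\section{Estimating the number of generators}\label{sec:generators}

We now bound the two dimensions in \eqref{eq:admissible}. Our reference for cyclotomic fields is \cite{Washington}.

\subsection{Bounds from class groups}\label{sec:crude}

\begin{proposition}\label{prop:crude}
Let $S_f$ be the set of finite places in $S$. Then
\begin{align}
 \dim H^1(G_{L,S},\F)&\le\tfrac12[L:\Q]+|S_f|+\rk_\ell\Cl(L)
 \le N\ell\Bigl(4+\frac{\log m}{\log\ell}\Bigr),\label{eq:s-bound}\\
 \dim W&\le\tfrac12N+1+\rk_\ell\Cl(L_0).\label{eq:W-crude}
\end{align}
\end{proposition}

\begin{proof}
Let $k$ be a totally imaginary number field, and let $\Sigma$ be a finite set of its finite places. Consider the classes in $k^\times/k^{\times\ell}$ whose valuations outside $\Sigma$ are divisible by $\ell$. They form an extension of the $\ell$-torsion of the $\Sigma$-class group by the group of $\Sigma$-units modulo $\ell$-th powers. By Dirichlet's theorem, this space has dimension at most $\frac12[k:\Q]+|\Sigma|+\rk_\ell\Cl(k)$.

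For $k=L_0$ and $\Sigma$ the single place above $q$, this space contains $W$, by \eqref{eq:valuations}. This proves \eqref{eq:W-crude}. For $k=L$ and $\Sigma=S_f$, Kummer theory identifies it with $H^1(G_{L,S},\F)$. This proves the first inequality in \eqref{eq:s-bound}.

Put $d=[L:\Q]\le N\ell$. Each of $q$ and $\ell$ is ramified in $L$, so $|S_f|\le d$. The discriminant $D_L$ satisfies $|D_L|\le(m\ell)^d$. Every ideal class contains an integral ideal of norm at most $|D_L|^{1/2}$. The number of such ideals is at most $|D_L|\zeta_L(2)\le(2m\ell)^d$. Thus $\rk_\ell\Cl(L)\le d\log(2m\ell)/\log\ell$, and the second inequality follows.
\end{proof}

For large prime $m$, the known bounds for $\rk_\ell\Cl(L_0)$ are too weak to use in \eqref{eq:W-crude}. In the rest of this section we suppose that $m=p\ne\ell$ is prime, and we estimate $W$ directly.

Fix a primitive $p$-th root of unity $\zeta$, put $\eta=y-\zeta x$, and let $\iota$ be complex conjugation. As a Galois module, $W$ is generated by $1-\zeta$ and $\eta$. Since $\ell$ is odd,
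\begin{equation}\label{eq:plus-minus}
 W=W^+\oplus W^-,\qquad W^\pm=(1\pm\iota)W.
\end{equation}

\subsection{The odd part}\label{sec:odd}

\begin{proposition}\label{prop:odd}
We have $\dim W^-\le\frac12N-\lfloor\sqrt p\rfloor+2$.
\end{proposition}

\begin{proof}
The roots of unity in $L_0$ have order prime to $\ell$, so they are $\ell$-th powers. Every unit $\varepsilon$ has the property that $\varepsilon^{1-\iota}$ is a root of unity, and so does $1-\zeta$. In particular, $W^-$ is generated by $\eta^{1-\iota}$. It is therefore a quotient of $(1-\iota)\F[\Gal(L_0/\Q)]$, which has dimension $N/2$.

Write $\sigma_b(\zeta)=\zeta^b$. By Stickelberger's theorem \cite[Section 6.2]{Washington}, the elements
\begin{equation}\label{eq:stickelberger}
 \theta_a=\sum_{b=1}^{p-1}\Bigl\lfloor\frac{ab}p\Bigr\rfloor\sigma_b^{-1}\qquad(2\le a\le p-1)
\end{equation}
annihilate $\Cl(L_0)$. By \eqref{eq:valuations}, we have $(\eta)=\mathfrak a^\ell(1-\zeta)^k$ for an ideal $\mathfrak a$ and an integer $k$. So $\eta^{\theta_a}$ is the product of a unit, a power of $1-\zeta$ and an $\ell$-th power. It follows that $\eta^{(1-\iota)\theta_a}$ is an $\ell$-th power.

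For $2\le a\le\sqrt p$, the first nonzero coefficient of $\theta_a$ occurs at $b=\lceil p/a\rceil$ and equals $1$. These values of $b$ are distinct, because $p/(a-1)-p/a>1$. Hence these $\lfloor\sqrt p\rfloor-1$ elements are linearly independent modulo $\ell$. Finally,
\[
 (1-\iota)\theta_a=2\theta_a-(a-1)\sum_b\sigma_b.
\]
So the elements $(1-\iota)\theta_a$ span a space of dimension at least $\lfloor\sqrt p\rfloor-2$, and this space maps to zero in $W^-$.
\end{proof}

\subsection{The even part}\label{sec:even}

Let $F=\Q(\mu_p)^+$ and $H=\Gal(F/\Q)$, a cyclic group of order $N/2$. Put
\begin{equation}\label{eq:eps}
 \varepsilon=(1-\zeta)(1-\zeta^{-1}),\qquad\nu=\eta^{1+\iota}.
\end{equation}
Choose rational primes $\varpi_1,\dots,\varpi_k$, with $k\ge1$, that split completely in $F$ and such that the primes above them generate $\Cl(F)$. Put $\Sigma=\{\infty,p,\varpi_1,\dots,\varpi_k\}$ and $E=\mathcal O_{F,\Sigma}^\times\otimes\Z_\ell$, written additively. Choose a prime $\mathfrak p_j$ above each $\varpi_j$, and define $\Z_\ell[H]$-linear maps by
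\begin{equation}\label{eq:phi}
 \phi_j:E\longrightarrow\Z_\ell[H],\qquad
 \phi_j(w)=\sum_{\sigma\in H}\ord_{\mathfrak p_j}(\sigma w)\,\sigma^{-1}.
\end{equation}

The following proposition is a known case of the Rubin--Stark conjecture, written in the form that we need. It allows us to include the primes $p\equiv1\pmod\ell$.

\begin{proposition}\label{prop:rubin}
The $\Z_\ell[H]$-module $E$ is free of rank $k+1$. The element $\varepsilon$ lies in the image of the contraction map
\begin{equation}\label{eq:contraction}
 \phi_1\wedge\dots\wedge\phi_k:\ \textstyle\bigwedge^{k+1}_{\Z_\ell[H]}E\longrightarrow E.
\end{equation}
\end{proposition}

\begin{proof}
There is one place of $F$ above $p$, and the other places of $\Sigma$ split completely. So the module $X_\Sigma$ of degree-zero divisors supported above $\Sigma$ is free of rank $k+1$ over $\Z[H]$. The set $\Sigma$ contains the ramified places, and the $\Sigma$-class group of $F$ is trivial. Tate's theorem \cite[Chapter II, Section 5]{Tate} therefore gives an exact sequence
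\[
 0\longrightarrow\mathcal O_{F,\Sigma}^\times\longrightarrow A\longrightarrow B\longrightarrow X_\Sigma\longrightarrow0
\]
with $A$ and $B$ cohomologically trivial. Hence $E$ is cohomologically trivial. It is also torsion-free, since $F$ is real and $\ell$ is odd, so it is projective. Dirichlet's theorem gives $E\otimes\Q_\ell\simeq\Q_\ell[H]^{k+1}$. As $\Z_\ell[H]$ is a product of local rings, $E$ is free of rank $k+1$.

Choose an odd prime $\tau\notin\Sigma$ with $\tau\equiv1\pmod p$ and $\tau\equiv2\pmod\ell$. The group $\mathcal O_{F,\Sigma,\tau}^\times$ of $\Sigma$-units congruent to $1$ modulo $\tau$ is torsion-free. Its index in $\mathcal O_{F,\Sigma}^\times$ is prime to $\ell$.

Let $\Omega$ be the Rubin--Stark element of rank $k+1$ attached to $F/\Q$, $\Sigma$ and $\{\tau\}$. Rubin's Conjecture B$'$ \cite{Rubin} asserts that $\Omega$ lies in $\Q\otimes\bigwedge^{k+1}\mathcal O_{F,\Sigma,\tau}^\times$, and that $(f_0\wedge\dots\wedge f_k)(\Omega)\in\Z[H]$ for all $H$-homomorphisms $f_i:\mathcal O_{F,\Sigma,\tau}^\times\to\Z[H]$. For abelian extensions of $\Q$ this conjecture is a theorem of Burns \cite{Burns}, based on work of Burns and Greither \cite{BG}. Since $E$ is free, it implies $\Omega\in\bigwedge^{k+1}E$.

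By \cite[Proposition 5.2]{Rubin}, the image of $\Omega$ under \eqref{eq:contraction} is, up to sign, the element of rank one attached to $\{\infty,p\}$ and $\{\tau\}$. That element is a conjugate of $\frac12(1-\tau)\varepsilon$, up to sign. The factor $\frac12(1-\tau)$ is a unit of $\Z_\ell$.
\end{proof}

\begin{proposition}\label{prop:even}
We have $\dim W^+\le\frac12N$.
\end{proposition}

\begin{proof}
Put $R=\F[H]$. The space $W^+$ is a quotient of the submodule $R\varepsilon+R\nu$ of $F^\times/F^{\times\ell}$. We regard $\overline E=E/\ell E$ as a submodule of $F^\times/F^{\times\ell}$.

By \eqref{eq:valuations}, the valuations of $\nu$ away from $p$ are divisible by $\ell$. Since the $\Sigma$-class group is trivial, the class of $\nu$ lies in $\overline E$. For the same reason of divisibility, it lies in the kernel of the map $\overline\phi:\overline E\to R^k$ induced by $(\phi_1,\dots,\phi_k)$.

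The ring $R$ is a quotient of a polynomial ring in one variable over $\F$, so $\overline\phi$ has a Smith normal form. Choose a basis $w_1,\dots,w_{k+1}$ of $\overline E$ and a basis of $R^k$ such that
\begin{equation}\label{eq:smith}
 \overline\phi\Bigl(\sum_{j=1}^{k+1}y_jw_j\Bigr)=(d_1y_1,\dots,d_ky_k).
\end{equation}
The reduction of \eqref{eq:contraction} modulo $\ell$ then has image $Rd_1\cdots d_kw_{k+1}$. By Proposition~\ref{prop:rubin}, we have $\varepsilon=\delta w_{k+1}$ in $\overline E$, where $\delta$ is divisible by every $d_j$.

Write $\nu=\sum_jy_jw_j$. Then $d_jy_j=0$ for $j\le k$, so
\begin{equation}\label{eq:cyclic}
 \delta\nu=\delta y_{k+1}w_{k+1}=y_{k+1}\varepsilon.
\end{equation}
Thus $(R\varepsilon+R\nu)/R\varepsilon$ is a quotient of $R/\delta R$, while $R\varepsilon\simeq\delta R$. Adding dimensions gives $\dim(R\varepsilon+R\nu)\le\dim R=N/2$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

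\subsection{Proof of Theorem~\ref{thm:cyclotomic}}\label{sec:proof-cyclotomic}

\begin{proof}
If $xy=0$, then $\max(|x|,|y|)=1$. Otherwise, by Proposition~\ref{prop:criterion}, it suffices to verify \eqref{eq:admissible}.

\emph{Case (i).} Write $m=p$ and $\sqrt p=\lambda\ell$, so that $\lambda\ge14$. By Propositions~\ref{prop:crude}, \ref{prop:odd} and~\ref{prop:even}, we may take
\begin{equation}\label{eq:case-one}
 s_1=N-\lfloor\sqrt p\rfloor+2,\qquad
 s=\Bigl\lfloor N\ell\Bigl(4+\frac{\log p}{\log\ell}\Bigr)\Bigr\rfloor.
\end{equation}
Since $\ell\ge3$, we have $\log p/\log\ell\le2+1.83\log\lambda$. Also $N/(N-2)\le1.01$. For $\lambda\ge14$, it follows that
\[
 \frac s{N-2}\le1.01\,\ell\,(6+1.83\log\lambda)\le\Bigl(\lambda-\frac53\Bigr)\ell\le\sqrt p-5\le N-2-s_1.
\]
This gives \eqref{eq:admissible}.

\emph{Case (ii).} Write $m=\ell=p$. Then $L=L_0$, $N=p-1$ and $|S_f|=1$. By Proposition~\ref{prop:crude}, we may take
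\begin{equation}\label{eq:case-two}
 s_1=s=\frac{p+1}2+\rk_p\Cl(L),
\end{equation}
and we must show that $s\le p-3$. The primes $7\le p\le31$ are regular, and for them $s=(p+1)/2\le p-3$.

Let $p\ge37$, and let $h^-$ be the relative class number of $L$. The reflection theorem \cite[Section 10.2]{Washington} gives $\rk_p\Cl(L)\le2\log h^-/\log p$. We have $h^-=2p\prod_\chi|B_{1,\chi}/2|$, where $\chi$ runs over the odd characters modulo $p$. By orthogonality, the mean of $|B_{1,\chi}|^2$ over these characters is
\[
 2\sum_{a=1}^{p-1}\Bigl(\frac ap-\frac12\Bigr)^2=\frac{(p-1)(p-2)}{6p}<\frac p6.
\]
The inequality of the means gives the classical bound $h^-\le2p(p/24)^{(p-1)/4}$. Hence
\[
 s\le p+\frac{2\log(2p)}{\log p}-\frac{(p-1)\log24}{2\log p}\le p+3-15<p-3.
\]

\emph{Case (iii).} Write $m=q^k$. If $q\ge200\ell^2$, the identity $\Phi_m(x,y)=\Phi_q(x^{m/q},y^{m/q})$ reduces the assertion to case (i).

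There remain finitely many primes $q$. For each of them, $\rk_\ell\Cl(\Q(\mu_{q^k}))$ is bounded as $k$ varies. This is Washington's theorem \cite{Washington78} when $q\ne\ell$. When $q=\ell$, it follows from the vanishing of the $\mu$-invariant, proved by Ferrero and Washington \cite{FW}. Proposition~\ref{prop:crude} therefore allows us to take
\[
 s_1=\tfrac12N+O_\ell(1),\qquad s=O_\ell(N\log m).
\]
Since $N\ge m/2$, condition \eqref{eq:admissible} holds for all $m\ge m_0(\ell)$, for a suitable $m_0(\ell)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:fermat}}\label{sec:proof-fermat}

\begin{proof}
We may assume that $xyz\neq0$, since otherwise $\max(|x|,|y|)=1$. Every sufficiently large $n$ is divisible by a prime power $m'=q^k\ge\max(m_0(\ell),|C|)$. For the last assertion of the theorem, take $m'=p$ instead. Put $X=x^{n/m'}$ and $Y=y^{n/m'}$.

If $q=2$ and the sign in \eqref{eq:main} is $+$, put $m=2m'$. The left side of \eqref{eq:main} is then $\Phi_m(X,Y)$. In all other cases put $m=m'$. After changing the sign of $Y$ if necessary, the left side is
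\begin{equation}\label{eq:factor}
 X^m-Y^m=\Phi_m(X,Y)\,(X^{m/q}-Y^{m/q}).
\end{equation}

Let $\varpi\neq q$ be a prime dividing $\Phi_m(X,Y)$. Then $X/Y$ has order exactly $m$ modulo $\varpi$. So $\varpi$ does not divide $X^{m/q}-Y^{m/q}$. Also $\varpi\equiv1\pmod m$, so $\varpi>|C|$. It follows from \eqref{eq:main} that $\ord_\varpi\Phi_m(X,Y)$ is divisible by $r$, and hence by $\ell$.

As $\Phi_m(X,Y)$ is positive, the coprime pair $(X,Y)$ gives a solution of \eqref{eq:cyclotomic}. Theorem~\ref{thm:cyclotomic} now yields \eqref{eq:main-bound}, because $\varphi(m)\le n$, $\ell\le r$ and $\max(|x|,|y|)\le\max(|X|,|Y|)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:catalan}}\label{sec:proof-catalan}

\begin{proof}
Write $X=x/y$ in lowest terms. Then $Y^r=(x^n\pm y^n)/y^n$, and this fraction is also in lowest terms. Hence $x^n\pm y^n=Cz^r$ for some integer $z$ and some $C\in\{1,-1\}$. For $n\ge\max(n_0(r,1),n_0(r,-1))$, Theorem~\ref{thm:fermat} bounds $h(X)=\log\max(|x|,|y|)$ as in \eqref{eq:catalan}.
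\end{proof}

\end{document}
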